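\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}

\title{Every compact toric Sasaki manifold admits an extremal metric}
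\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact toric contact manifold of Reeb type, in every dimension, carries a compatible extremal Sasaki metric, and that the Reeb fields of such metrics accumulate at every edge of the Reeb cone.
Near an edge, the characteristic polytope has approximately separable coordinates, whatever its combinatorics.
In these coordinates the Donaldson--Futaki functional splits into a non-negative part, governed by one function of one variable, and a smaller part, governed by a facet.
Uniform stability then follows by induction on the dimension.
We also show that the analogous statement for constant scalar curvature is false: for each $b\geq5$ there is a simply connected toric contact $5$-manifold of Reeb type with second Betti number $b$ that has no compatible toric Sasaki metric of constant scalar curvature, for any Reeb field.
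\end{abstract}

\maketitle

A Sasaki manifold with a torus symmetry has a whole cone of Reeb vector fields, so the search for a canonical metric includes the search for a suitable Reeb field.
Boyer, Galicki and Simanca \cite{BGS} defined extremal Sasaki metrics, the odd-dimensional counterparts of Calabi's extremal K\"ahler metrics \cite{Ca}, and showed that their Reeb fields form an open subset of this cone.
This subset can be empty \cite{BvC,BHLT2}.
Whether it can be empty for a toric manifold has, to our knowledge, remained open, and so has the corresponding question for constant scalar curvature, studied by Legendre \cite{Le}.
We refer to \cite{BHLT1} for a survey of existence problems in this area.

This paper answers both questions.
A compact toric Sasaki manifold always has a Reeb field admitting an extremal metric, but it need not have one admitting a metric of constant scalar curvature.\\

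The known existence results require either a condition on the Chern class or a special shape of the momentum cone.
When the real first Chern class of the contact distribution vanishes, Futaki, Ono and Wang \cite{FOW} obtained a Sasaki--Einstein metric for the volume-minimising Reeb field of \cite{MSY}.
Without this assumption, Legendre \cite{Le} proved that some Reeb field has vanishing Futaki invariant, a result extended beyond the toric case in \cite{BHL}.
She also obtained metrics of constant scalar curvature on the $5$-manifolds whose momentum cone has four facets.
Further existence results concern joins and circle bundles over admissible projective bundles \cite{AC,ACL,BHLT2,BT}.
For recent related work on scalar-flat cones and on the toric CR Yamabe problem, see \cite{ALP,LST}.

For a general cone the difficulty is stability.
Each Reeb field cuts a labelled polytope out of the momentum cone, and an extremal metric can exist only if the Donaldson--Futaki functional of this polytope is non-negative on convex functions.
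Unstable polygons were found by Donaldson \cite{Do} and by Wang and Zhou \cite{WZ}.
The latter also showed that every toric surface has an extremal K\"ahler class, but there one may move the edges independently, whereas a change of Reeb field is only a projective transformation.\\

Our approach shares features with the toric separable geometries of P\'u\v{c}ek \cite{Pu}, which build on the CR twists of Apostolov and Calderbank \cite{AC}.
There, the quotients of a toric CR manifold by all of its Reeb fields are described at once, in coordinates whose level sets are hyperplanes and whose coordinate curves are therefore straight lines.
The extremality equation then becomes a problem about functions of one variable.
Only special polytopes carry such coordinates.

We observe that \emph{every} simple cone acquires one approximately separable coordinate when the Reeb field is close to an edge of the Reeb cone.
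The polytope is then close to a pyramid over one of its facets.
Away from the apex it can be ruled by straight segments in a way that respects the remaining facets, and a separable profile along these segments accounts for the leading term of the Donaldson--Futaki functional.
The scalar curvature of the separable model is negative at the apex, and for this reason the facets crowded there do no harm.
On the null space of the leading term, the next term is the functional of the base facet.
This two-step structure is familiar from adiabatic constructions such as \cite{Fi}.\\

The splitting of the functional is Proposition~\ref{splitting}.
Proposition~\ref{step} deduces that uniform stability passes from a facet to the whole cone, and Theorem~\ref{main} is the resulting existence theorem.
The $5$-manifolds without constant scalar curvature metrics appear in Theorem~\ref{nocsc}.
Like the unstable polygons of \cite{Do,WZ}, they come from cutting corners, but here all Reeb fields have to be excluded simultaneously.

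The passage from uniform stability to existence rests on the estimates of Chen and Cheng \cite{CC1,CC2}.
These were applied to extremal K\"ahler metrics in \cite{He1}, to Sasaki metrics of constant scalar curvature in \cite{He2}, and to Delzant polytopes in \cite{LLS}.
We need the extremal Sasaki case, and prove it in Section~\ref{appendix}.
We claim no novelty for the method of that section.

Our argument does not say how close to an edge the Reeb field must be.
It also leaves open the constant scalar curvature question for $5$-manifolds with second Betti number $2$, $3$ or $4$, and we give no counterexamples in higher dimensions.

\tableofcontents

\section{Background}

\subsection{Toric Sasaki geometry}
Let $\h$ be a real vector space of dimension $m+1\geq2$.
A \emph{labelled cone} is a cone
\[
\cC=\{x\in\h^*\mid \ell_1(x)\geq0,\ldots,\ell_d(x)\geq0\}
\]
with non-empty interior and containing no line, together with the \emph{labels} $\ell_j\in\h$, one for each facet.
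It is \emph{simple} if each of its edges lies on exactly $m$ facets.
Its \emph{Reeb cone} $\h_+$ consists of the $\beta\in\h$ which are positive on $\cC\setminus\{0\}$.
The edges of the closure of $\h_+$ are spanned by the labels.
For $\beta\in\h_+$, the \emph{characteristic polytope} $P_\beta=\cC\cap\{\beta=1\}$ is labelled by the restrictions of the $\ell_j$.

Given a lattice in $\h$, the cone is \emph{good} if the labels vanishing on any given non-zero face are part of a basis of the lattice.
Good cones are simple.
They are the momentum cones of the compact connected toric contact manifolds $(N,\mathcal D)$ of Reeb type and dimension $2m+1$ \cite{BG,Ler1}, and these are the contact manifolds underlying compact toric Sasaki manifolds.

For a simple labelled polytope $P$, let $\cU(P)$ be the set of \emph{symplectic potentials}.
These are the functions $u$ such that $u-\sum_j\ell_j\log\ell_j$ is smooth on $P$ and $u$ has positive definite Hessian on the interior of $P$ and of each face.
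The toric Sasaki metrics compatible with $(N,\mathcal D)$ and with Reeb field $\beta$ are described by the potentials $u\in\cU(P_\beta)$ \cite{Ab,Le,MSY}.
Up to a positive constant factor, the transversal scalar curvature is
\[
S(u)=-\sum_{i,j}\partial_i\partial_ju^{ij},
\]
where $(u^{ij})$ is the inverse Hessian.
The metric is \emph{extremal} if and only if $S(u)$ is affine, and it has constant scalar curvature if and only if $S(u)$ is constant.

\subsection{Stability of labelled polytopes}
Fix a Lebesgue measure $dx$ on $P$, and define $d\sigma$ on the facet $\{\ell_j=0\}$ by $|d\ell_j\wedge d\sigma|=dx$.
For $A\in C^\infty(P)$ put
\[
\cL_A(f)=\int_{\partial P}f\,d\sigma-\int_PfA\,dx .
\]
Donaldson's integration by parts formula \cite[\S3.3]{Do}, which does not use integrality of the labels, states that
\begin{equation}\label{parts}
\cL_{S(u)}(f)=\int_P\sum_{i,j}u^{ij}f_{ij}\,dx
\qquad\text{for } u\in\cU(P),\quad f\in C^\infty(P)\cup\cU(P).
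\end{equation}
By approximation, $\cL_{S(u)}\geq0$ on all continuous convex functions.
There is a unique affine function $A_P$ such that the \emph{Donaldson--Futaki functional} $\cL_P:=\cL_{A_P}$ vanishes on affine functions.
By \eqref{parts}, $u$ is extremal exactly when $S(u)=A_P$.

\begin{defn}[cf.\ \cite{Do,CLS}]
A convex function $f$ is \emph{normalised} at an interior point $x_0$ if $f\geq f(x_0)=0$.
The labelled polytope $P$ is \emph{uniformly stable} if, for some interior point $x_0$ and some $\lambda>0$,
\[
\cL_P(f)\geq\lambda\int_{\partial P}f\,d\sigma
\]
holds for all continuous convex $f$ normalised at $x_0$.
\end{defn}

This notion is invariant under affine isomorphisms and under rescaling of $dx$.
For $f$ normalised at $x_0$ and $0\leq\theta<1$, write $f^\theta(x)=f(x_0+\theta(x-x_0))$ and $P^\theta=x_0+\theta(P-x_0)$.
Then $f^\theta$ increases with $\theta$ and is at most $f$, so polar coordinates centred at $x_0$ give
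\begin{equation}\label{collar}
\int_{P\setminus P^\theta}f\,dx\leq(1-\theta)\max_j\ell_j(x_0)\int_{\partial P}f\,d\sigma .
\end{equation}
We shall also use that a lower semicontinuous convex function on $P$, finite on the interior, is at each boundary point the limit of its values along any segment from the interior \cite[Theorem~7.5]{Ro}.

\begin{lemma}\label{lsc}
Let $P$ be uniformly stable.
Let $g:P\to\R\cup\{+\infty\}$ be convex, lower semicontinuous, finite on the interior and integrable over $\partial P$.
If $\cL_P(g)\leq0$, then $g$ is affine.
\end{lemma}
\begin{proof}
After subtracting an affine function, $g$ is normalised at $x_0$.
It is integrable over $P$ by \eqref{collar}.
The functions $g^\theta$ are continuous, convex and normalised, and they increase to $g$.
Monotone convergence gives $\cL_P(g)\geq\lambda\int_{\partial P}g\,d\sigma$, so $g=0$ by \eqref{collar}.
\end{proof}

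\begin{example}\label{interval}
Every labelled interval $[a,b]$ is uniformly stable.
Indeed, let $\sigma_a,\sigma_b>0$ be the masses of its endpoints.
Let $H$ be the polynomial of degree at most three with $H(a)=H(b)=0$, $H'(a)=\sigma_a$ and $H'(b)=-\sigma_b$.
Then $H/((x-a)(b-x))$ is affine and positive at both endpoints, hence positive on $[a,b]$.
Integration by parts gives $A_P=-H''$ and $\cL_P(f)=\int Hf''$.
For normalised $f$ we have $f(a)+f(b)\leq C\int(x-a)(b-x)f''$, which proves the claim.
The equation $u''=1/H$ defines an extremal potential.
\end{example}

The following is proved in Section~\ref{appendix}.

\begin{proposition}\label{existence}
Let $\cC$ be a good cone and $\beta\in\h_+$.
If $P=P_\beta$ is uniformly stable, then there is $u\in\cU(P)$ with $S(u)=A_P$.
\end{proposition}

\subsection{The separable profile}
Our profile also arises in the twisted products of \cite[\S4.3]{Pu}.
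With twisting function $\langle\mu,\beta\rangle=x$, the separable coordinate $x$ contributes the term $dx^2/(xA(x))$ to the metric.
Take $A(x)=x-1$, for which the untwisted factor is the flat plane, and pass to the momentum coordinate $s=1/x$.
The term becomes $s^{m-1}ds^2/\Theta_0(s)$ with $\Theta_0(s)=s^{m+1}(1-s)$.
Its contribution to the scalar curvature is the affine function $-s^{1-m}\Theta_0''$, which is negative at $s=0$.

We use the shifted profiles
\[
\Theta_a(s)=\frac{(s-a)^{m+1}(1-s)}{(1-a)^{m+1}},\qquad s\in[a,1],\quad 0\leq a<1 .
\]
Differentiation gives
\begin{equation}\label{pa}
\Theta_a''(s)=(s-a)^{m-1}p_a(s),\qquad
p_a(s)=\frac{m+1}{(1-a)^{m+1}}\big(m+2a-(m+2)s\big).
\end{equation}
Since $\Theta_a(a)=\Theta_a'(a)=\Theta_a(1)=0$ and $\Theta_a'(1)=-1$, every continuous convex function $h$ on $[a,1]$ satisfies
\begin{equation}\label{oneD}
h(1)+\int_a^1h\,\Theta_a''\,ds=\int_{(a,1)}\Theta_a\,h''\geq0,
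\end{equation}
where $h''$ is a measure.
In particular,
\begin{equation}\label{moments}
\int_0^1\Theta_0''\,ds=-1,\qquad\int_0^1(1-s)\,\Theta_0''\,ds=0 .
\end{equation}

\section{Separable coordinates near an edge of the Reeb cone}\label{sepsec}
This section describes the characteristic polytope of a Reeb vector close to the label $\ell_1$.
We rescale the polytope, rule it by straight segments away from its apex, and split its Donaldson--Futaki functional accordingly.
Throughout, $\cC$ is a simple labelled cone and $m\geq2$.
No lattice is needed.

\subsection{The rescaled polytope}
Let $V=\ker\ell_1\subset\h^*$ and $\cC'=\cC\cap V$.
Let $J$ be the set of $j\neq1$ whose facet meets $\cC'$ outside the origin.
Because $\cC$ is simple, $\cC'$ is a simple labelled cone with labels $\ell_j|_V$, $j\in J$.

Fix $\gamma\in\h$ positive on $\cC'\setminus\{0\}$, and put
\[
E=V\cap\{\gamma=1\},\qquad Q=\cC'\cap E,\qquad \beta_\e=\ell_1+\e\gamma .
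\]
For small $\e>0$, $\beta_\e$ is positive on each edge of $\cC$, so $\beta_\e\in\h_+$.
From now on $\e$ is small, and $C$ denotes constants independent of $\e$.

Choose $e\in\h^*$ with $\ell_1(e)=1$ and $\gamma(e)=0$, and set $c_j=\ell_j(e)$.
We use $y=\e w$ as an affine coordinate of the point $te+w$, $w\in V$, of the hyperplane $\{\beta_\e=1\}$.
With $s=\gamma(y)$, we have $t=1-s$.
The polytope $P_{\beta_\e}$ becomes
\[
P_\e=\{y\in V\mid s\leq1,\ \ \ell^\e_j(y):=\ell_j(y)+\e c_j(1-s)\geq0\ \text{ for } j\neq1\},
\]
with labels $1-s$ and $\ell_j^\e/\e$.

The edge of $\cC$ through $te+w$ gives the vertex $\e w/(t+\e\gamma(w))$.
This is a vertex of $Q$ if $t=0$, and it is $O(\e)$ otherwise.
Hence $P_\e$ converges to the pyramid $P_0=\{sz\mid 0\leq s\leq1,\ z\in Q\}$, and
\begin{equation}\label{size}
|y|\leq C\max(s,\e)\qquad\text{on }P_\e .
\end{equation}
The facets of $P_\e$ with index in $J$ converge to the lateral facets of $P_0$.
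Those with index outside $J\cup\{1\}$ have diameter $O(\e)$.

Choose Lebesgue measures with $dy=s^{m-1}ds\,dz$ for $y=sz$, $z\in E$.
Let $B_\e(f)$ be the integral of $f$ over the facets $j\neq1$ of $P_\e$, for the boundary measure defined by the functions $\ell_j^\e$.
Writing $\cL_\e$ and $A_\e$ for the functional and the affine function of $P_{\beta_\e}$, we have
\begin{equation}\label{Leps}
\cL_\e(f)=\int_Qf\,dz+\e B_\e(f)-\int_{P_\e}fA_\e\,dy .
\end{equation}
For $f$ continuous near $P_0$, the description of the facets above gives
\[
B_\e(f)\longrightarrow B_0(f):=\int_0^1\!\int_{\partial Q}f(sz)\,s^{m-2}\,d\sigma(z)\,ds .
\]

\subsection{A ruling by straight segments}
For $s>0$, the slice of $P_\e$ at level $s$ is $sQ_\delta$, where
\[
\delta=\e\,\frac{1-s}{s},\qquad Q_\delta=\{z\in E\mid \ell_j(z)+\delta c_j\geq0\ \text{ for } j\neq1\}.
\]

\begin{lemma}\label{field}
There is a smooth compactly supported vector field $X$ on $E$ such that, for small $\delta\geq0$, the map $z\mapsto z+\delta X(z)$ is a diffeomorphism of $E$ taking $Q$ onto $Q_\delta$.
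\end{lemma}
\begin{proof}
At a point of $Q$, the differentials of the labels vanishing there are independent.
So there is a constant vector $X$ tangent to $E$ with $\ell_j(X)=-c_j$ for these labels.
A partition of unity gives a field $X$ with $\ell_j(X)=-c_j$ near $Q\cap\{\ell_j=0\}$, for each $j\in J$.

For small $\delta$ the map is a diffeomorphism of $E$.
The function $\ell_j(z+\delta X(z))+\delta c_j$ equals $\ell_j(z)$ near $Q\cap\{\ell_j=0\}$, and it is positive on the rest of $Q$.
Thus the interior and the boundary of $Q$ are mapped into the interior and the boundary of $Q_\delta$, respectively.
The image of the interior of $Q$ is therefore open and closed in the interior of $Q_\delta$, and so equals it.
\end{proof}

Fix $K$ so large that, for $0\leq\delta\leq1/K$, Lemma~\ref{field} applies and the Jacobian $D=\det(I+\delta\,dX)$ satisfies $|D^{-1}-1|\leq K\delta$.
Put $a=K\e$.
If $a\leq s\leq1$, then $\delta\leq\e/s\leq1/K$.
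Hence
\[
\Psi_\e(s,z)=sz+\e(1-s)X(z)=s\big(z+\delta X(z)\big)
\]
is a diffeomorphism from $[a,1]\times Q$ onto $P_\e\cap\{s\geq a\}$, and $\Psi_\e^*dy=s^{m-1}D\,ds\,dz$.
The level sets of $s$ are hyperplanes, and $\Psi_\e$ is affine in $s$.
These are the two properties of separable coordinates that we need.

\subsection{Splitting the functional}
A continuous convex function $f$ on $P_\e$ is convex along each segment of the ruling.
So \eqref{oneD} gives
\begin{equation}\label{R}
R_\e(f):=\int_Q\int_{(a,1)}\Theta_a\,\partial_s^2(f\circ\Psi_\e)\,dz
=\int_Qf\,dz+\int_{P_\e}f\,p_a\,G_\e\,dy\ \geq\ 0 ,
\end{equation}
where $G_\e=(1-a/s)^{m-1}D^{-1}$ for $s\geq a$, and $G_\e=0$ for $s<a$.
By the choice of $K$ we have $|D^{-1}-1|\leq a/s$ for $s\geq a$.
Since $m\geq2$, this implies
\begin{equation}\label{G}
(1-a/s)^m\leq G_\e\leq(1-a/s)^{m-1}(1+a/s)\leq1\qquad\text{for } s\geq a .
\end{equation}
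The upper bound is the reason for shifting the profile.
Define
\[
b_\e=-\frac{A_\e+p_a}{\e},\qquad U_\e=p_a\,\frac{1-G_\e}{\e},\qquad W_\e=b_\e+U_\e .
\]
The function $b_\e$ is affine.
Subtracting \eqref{R} from \eqref{Leps}, we arrive at the first assertion of the following proposition.

\begin{proposition}\label{splitting}
For every continuous convex function $f$ on $P_\e$,
\begin{equation}\label{split}
\cL_\e(f)=R_\e(f)+\e\Big(B_\e(f)+\int_{P_\e}fW_\e\,dy\Big).
\end{equation}
Moreover:
\begin{enumerate}
\item $W_\e\geq-C$ on $P_\e$.
\item On the interior of $P_0$, $W_\e$ converges pointwise to a function $W_0$ with $|W_0|\leq C/|y|$.
\item Let $f(sz)=c+s\,g(z)$, where $c\in\R$ and $g$ is integrable over $Q$ and over $\partial Q$. Then
\[
\cL'(f):=B_0(f)+\int_{P_0}fW_0\,dy=\frac1m\,\cL_Q(g).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{G}, $0\leq1-G_\e\leq C\e/\max(s,\e)$.
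Together with \eqref{size}, this gives $|U_\e|\leq C/\max(s,\e)\leq C/|y|$.
By \eqref{pa}, $p_a>0$ for $s<1/2$, so $U_\e\geq0$ there.
For $s\geq1/2$ the function $U_\e$ is bounded.
Thus $U_\e\geq-C$ on $P_\e$.
At an interior point $y=sz$ of $P_0$,
\[
U_\e(y)\longrightarrow U_0(y)=p_0(s)\,\frac{(m-1)K+(1-s)\dv X(z)}{s}.
\]

If $f$ is affine, then $\cL_\e(f)=R_\e(f)=0$, and \eqref{split} reads
\begin{equation}\label{aff}
\int_{P_\e}fb_\e\,dy=-B_\e(f)-\int_{P_\e}fU_\e\,dy .
\end{equation}
The function $1/|y|$ is locally integrable because $m\geq2$, so the right hand side converges by dominated convergence.
The $L^2(P_\e)$ inner product on affine functions converges to that of $P_0$.
Hence $b_\e$ converges to an affine function $b_0$.
This proves (1) and (2), with $W_0=b_0+U_0$.
The limit of \eqref{aff} shows that $\cL'$ vanishes on affine functions.

In (3) we may therefore take $c=0$.
By \eqref{pa} and \eqref{moments},
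\[
\int_0^1s^mU_0(sz)\,ds=\int_0^1\Theta_0''\,\big((m-1)K+(1-s)\dv X(z)\big)\,ds=-(m-1)K .
\]
Also, $\int_0^1s^mb_0(sz)\,ds$ is affine in $z$.
Consequently
\[
\cL'(f)=\frac1m\Big(\int_{\partial Q}g\,d\sigma-\int_QgA'\,dz\Big)
\]
for some affine function $A'$ on $Q$.
If $g$ is affine, then $f$ is linear and $\cL'(f)=0$.
Therefore $A'=A_Q$.
\end{proof}

\section{Extremal metrics}
This section shows that uniform stability of a facet implies uniform stability for Reeb vectors near the corresponding edge of the Reeb cone.
The existence theorem follows by induction along a flag of faces.

\subsection{From a facet to the cone}
We keep the notation of Section~\ref{sepsec}.

\begin{proposition}\label{step}
If $Q$ is uniformly stable, then $P_{\ell_1+\e\gamma}$ is uniformly stable for all sufficiently small $\e>0$.
\end{proposition}
\begin{proof}
Fix an interior point $y_0$ of $P_0$.
It suffices to find $\lambda>0$ such that
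\[
\cL_\e(f)\geq\lambda\e\Big(\int_Qf\,dz+B_\e(f)\Big)
\]
for all small $\e$ and all continuous convex $f$ on $P_\e$ normalised at $y_0$.
Suppose that this fails.
Then there are $\e_k\to0$ and normalised $f_k$ with
\begin{equation}\label{contra}
\int_Qf_k\,dz+B_k(f_k)=1,\qquad \cL_k(f_k)\leq\e_k/k,
\end{equation}
where a subscript $k$ on $P,\cL,B,R,W,G,\Psi$ stands for $\e_k$.

\smallskip\noindent\emph{The limit.}
Apply \eqref{collar} to $P_k$ with the labels $1-s$ and $\ell_j^{\e_k}$.
It gives
\begin{equation}\label{UI}
\int_{P_k\setminus P_k^\theta}f_k\,dy\leq C(1-\theta),\qquad 0\leq\theta<1 .
\end{equation}
In particular, the integrals $\int_{P_k}f_k\,dy$ are bounded.
A subsequence of $f_k$ therefore converges locally uniformly on the interior of $P_0$ to a normalised convex function $f$.
By \eqref{UI} it also converges in $L^1(V)$, when all functions are extended by zero.
We give $f$ its lower semicontinuous boundary values on $\partial P_0$.

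\smallskip\noindent\emph{The limit is affine along rays.}
By \eqref{split}, \eqref{contra} and Proposition~\ref{splitting}(1),
\begin{equation}\label{Rsmall}
0\leq R_k(f_k)\leq C\e_k .
\end{equation}
So the non-negative measures $\partial_s^2(f_k\circ\Psi_k)$ tend to zero on compact subsets of the interior of $[0,1]\times Q$.
There, $f_k\circ\Psi_k$ converges locally uniformly to $f(sz)$.
Hence $f(sz)$ is affine in $s$ for every interior point $z$ of $Q$.
Its limit as $s\to0$ is $f(0)$, independently of $z$.
Thus
\[
f(sz)=f(0)+s\,g(z),\qquad 0<s<1,\quad z\in Q,
\]
with $f(0)$ finite and $g$ convex and lower semicontinuous on $Q$.

\smallskip\noindent\emph{The limit is zero.}
For fixed $\theta<1$ we have $f_k\geq f_k^\theta$ on $P_k$, and $f_k^\theta\to f^\theta$ uniformly on a neighbourhood of $P_0$.
So $\liminf B_k(f_k)\geq B_0(f^\theta)$.
Letting $\theta\to1$, we get
\[
B_0(f)\leq\liminf B_k(f_k)\leq1 .
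\]
In particular, $g$ is integrable over $\partial Q$, and hence over $Q$.
Fatou's lemma applied to $f_k(W_k+C)\geq0$, combined with the convergence in $L^1$, gives
\[
\int_{P_0}fW_0\,dy\leq\liminf\int_{P_k}f_kW_k\,dy .
\]
Now divide \eqref{split} by $\e_k$, and use $R_k(f_k)\geq0$ and \eqref{contra}.
We obtain
\begin{equation}\label{last}
\frac1m\,\cL_Q(g)=\cL'(f)\leq\limsup B_k(f_k)+\int_{P_0}fW_0\,dy\leq0 .
\end{equation}
By Lemma~\ref{lsc}, $g$ is affine, and so $f$ is affine.
Being normalised at an interior point, $f$ is zero.

\smallskip\noindent\emph{The contradiction.}
With $f=0$, \eqref{last} gives $B_k(f_k)\to0$.
By \eqref{R}, \eqref{G} and \eqref{Rsmall},
\[
\int_Qf_k\,dz\leq R_k(f_k)+C\int_{P_k}f_k\,dy\longrightarrow0 .
\]
This contradicts \eqref{contra}.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{stable}
Let $\cC$ be a simple labelled cone.
Each label of $\cC$ is a limit of vectors $\beta\in\h_+$ for which $P_\beta$ is uniformly stable.
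\end{proposition}
\begin{proof}
We use induction on $m$.
The case $m=1$ is Example~\ref{interval}.
For $m\geq2$, number the labels so that the given one is $\ell_1$.
By induction, the facet $\cC'$ has a Reeb vector whose characteristic polytope is uniformly stable.
Extend this vector to $\gamma\in\h$ and apply Proposition~\ref{step}.
\end{proof}

Combining this with Proposition~\ref{existence}, we obtain

\begin{thm}\label{main}
Every compact connected toric contact manifold of Reeb type admits a compatible toric extremal Sasaki metric.
The Reeb fields of such metrics accumulate at every edge of the Reeb cone.
\end{thm}

\begin{rem}
Unwinding the induction describes these Reeb fields.
Let $\ell_1,\ldots,\ell_m$ be the labels vanishing on an edge of $\cC$, in any order, and let $\gamma$ be positive on that edge.
Then
\[
\beta=\ell_1+\e_1\big(\ell_2+\e_2(\cdots+\e_{m-1}(\ell_m+\e_m\gamma))\big)
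\]
admits an extremal metric, provided that $\e_m,\e_{m-1},\ldots,\e_1>0$ are chosen sufficiently small, in this order.
By the openness theorem of \cite{BGS}, there are both quasi-regular and irregular extremal metrics.
\end{rem}

The extremal CR structure of Theorem~\ref{main} is torus-invariant, so each element of $\h_+$ is a Sasaki--Reeb field for it.
On the circle bundle of a polarised toric manifold we may pass to the regular one.
In the terminology of \cite{AC}, this gives

\begin{corollary}
Let $(M,L)$ be a smooth polarised toric variety.
Then $2\pi c_1(L)$ contains a torus-invariant K\"ahler metric which has an extremal CR twist.
\end{corollary}

\section{Constant scalar curvature}
This section shows that Theorem~\ref{main} fails for constant scalar curvature, already when $m=2$.
We derive an elementary necessary condition, and show that it is violated for every Reeb vector on certain squares with truncated corners.
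We then approximate these by good cones.

\subsection{A necessary condition}
Let $P$ be a labelled polygon with area $|P|$ and boundary mass $\sigma(\partial P)$.
Suppose that $S(u)$ is constant for some $u\in\cU(P)$.
By \eqref{parts} the constant is $\kappa:=\sigma(\partial P)/|P|$, and $\cL_\kappa\geq0$ on convex functions.

Let a chord cut off a region $\Omega\subset P$, and let $\Gamma$ be the corresponding arc of $\partial P$.
Let $l$ be the affine function vanishing on the chord with $\max_\Omega l=1$.
The mean of $l$ over the planar convex set $\Omega$ is at least $1/3$.
Testing $\cL_\kappa$ on $\max(l,0)$ gives
\begin{equation}\label{nec}
\frac{\sigma(\partial P)}{|P|}\leq3\,\frac{\sigma(\Gamma)}{|\Omega|}.
\end{equation}

To let the Reeb vector vary, fix a labelled polygon $\Pi$ in the plane $\{x_0=1\}\subset\R^3$, and consider the cone over it.
Reeb vectors are the affine functions $\beta$ which are positive on $\Pi$, and $P_\beta$ is the image of $\Pi$ under $p\mapsto p/\beta(p)$.
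Normalise the area form of $P_\beta$ so that its product with $d\beta$ is the volume form of $\R^3$.
Then a triangle $pqr\subset\Pi$ of area $|pqr|$, and an edge $pq$ of $\Pi$ of mass $\mu_{pq}$, have images of area and mass
\begin{equation}\label{proj}
\frac{|pqr|}{\beta(p)\beta(q)\beta(r)}\qquad\text{and}\qquad\frac{\mu_{pq}}{\beta(p)\beta(q)} ,
\end{equation}
respectively.
The second formula follows from the first, since a triangle with an edge as its base has area equal to half the mass of that edge times the value of its label at the opposite vertex.
Any positive masses $\mu_{pq}$ can be prescribed by scaling the labels.

\subsection{Truncated squares}
Let $v_1,\ldots,v_4$ be the consecutive vertices of a square with centre $o$.
Fix $d\geq8$ and $\nu=1/100$.
Consider a sequence of labelled $d$-gons $\Pi_k$ with the following properties.
\begin{enumerate}
\item[(a)] The vertices form four \emph{clusters}, each consisting of a fixed number, at least two, of consecutive vertices. The $i$th cluster converges to $v_i$.
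\item[(b)] The mass of each of the four \emph{long} edges, which join different clusters, tends to $\nu$.
\item[(c)] The mass of each of the remaining \emph{short} edges has a positive limit. These limits add up to $1$ in each of the clusters $1$ and $3$, and to $\nu$ in each of the clusters $2$ and $4$.
\end{enumerate}
Such sequences are obtained by cutting the corners of the square.

\begin{proposition}\label{squares}
For large $k$ and for every Reeb vector $\beta$ of the cone over $\Pi_k$, the polygon $P_\beta$ violates \eqref{nec} for some chord.
\end{proposition}
\begin{proof}
Suppose that, along a subsequence, there are Reeb vectors $\beta_k$ whose polygons $P_k$ satisfy \eqref{nec} for all chords.
The condition does not depend on the scale of $\beta_k$, so we normalise $\beta_k(o)=1/2$.
Then the $\beta_k$ are bounded, and we may assume $\beta_k(v_i)\to t_i\geq0$.
These limits satisfy $t_1+t_3=t_2+t_4=1$.

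Triangulating from $o$ and using \eqref{proj}, we find
\begin{equation}\label{area}
|P_k|=\sum_{pq}\frac{2|opq|}{\mu_{pq}}\,\sigma(pq),
\end{equation}
where $\sigma(pq)$ is the mass of the edge in $P_k$.
The coefficients $2|opq|/\mu_{pq}$ are bounded for long edges and tend to zero for short ones.
In particular, $\kappa_k=\sigma(\partial P_k)/|P_k|$ is bounded below by a positive constant.

We first show that all $t_i$ are positive.
At most two of them vanish, and if two do, they are adjacent.
This step uses only that the masses have positive limits, so we may renumber the clusters.

Suppose that $t_1=t_2=0$, so that $t_3=t_4=1$.
Let $p$ be the vertex of cluster $1$ adjacent to cluster $4$, and let $q$ be the vertex of cluster $2$ adjacent to cluster $3$.
Let $\Omega$ be the side of the chord $pq$ containing clusters $3$ and $4$.
By \eqref{proj},
\[
\sigma(\Gamma)\leq\frac{C}{\beta_k(p)}+\frac{C}{\beta_k(q)},\qquad
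|\Omega|\geq\frac1{C\beta_k(p)\beta_k(q)} .
\]
Now \eqref{nec} gives $\kappa_k\to0$, a contradiction.

Suppose that only $t_1$ vanishes.
The short edges of cluster $1$ have $\sigma$-mass tending to infinity.
For each of the two long edges meeting this cluster, the ratio of its $\sigma$-mass to that of the adjacent short edge of the cluster tends to zero.
All other edges have bounded $\sigma$-mass.
So \eqref{area} gives $\kappa_k\to\infty$.
However, a chord from cluster $2$ to cluster $4$ cuts off a region containing cluster $3$ for which $\sigma(\Gamma)/|\Omega|$ is bounded.
This contradicts \eqref{nec}.

Thus all $t_i$ are positive, and we return to the original numbering.
By the symmetry between clusters $2$ and $4$, assume $t_4\geq1/2$.
Put $M=1/t_1+1/t_3\geq4$.
Let $\Gamma$ consist of the short edges of cluster $4$ and the two long edges meeting it.
By \eqref{proj},
\begin{gather*}
\lim\frac{|\Omega|}{|P_k|}=\frac{1/t_4}{1/t_2+1/t_4}=t_2,\qquad
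\lim\sigma(\Gamma)=\nu\Big(\frac1{t_4^2}+\frac M{t_4}\Big)\leq3\nu M,\\
\lim\sigma(\partial P_k)\geq\frac1{t_1^2}+\frac1{t_3^2}+\frac\nu{t_2^2}\geq\frac{M^2}2+\frac\nu{t_2^2}\geq\frac{\sqrt{2\nu}\,M}{t_2}.
\end{gather*}
Inequality \eqref{nec} now gives $\sqrt{2\nu}\leq9\nu$, which is false for $\nu=1/100$.
\end{proof}

\subsection{Good cones}
We use Ekedahl's sieve \cite{Ek} in the following form \cite[\S9]{PS}.
Let $Y\subset\mathbb A^n_\Z$ be a closed subscheme of codimension at least two such that $Y(\mathbb F_p)\neq\mathbb F_p^n$ for every prime $p$.
Then every non-empty open cone in $\R^n$ contains a point of $\Z^n$ whose reduction modulo each prime lies outside $Y$.

\begin{thm}\label{nocsc}
For every $b\geq5$ there is a compact simply connected toric contact $5$-manifold of Reeb type, with second Betti number $b$, which admits no compatible toric Sasaki metric of constant scalar curvature, for any Reeb field.
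\end{thm}
\begin{proof}
Take $d=b+3$.
In the space $\mathbb A^{3d}_\Z$ of tuples $(\ell_1,\ldots,\ell_d)$, let $Y$ be the union of the loci $\{\ell_j\wedge\ell_{j+1}=0\}$, with indices modulo $d$.
It has codimension two.
A tuple of standard basis vectors in which cyclically consecutive entries differ lies outside $Y$ modulo every prime.
An integer tuple avoids $Y$ modulo all primes exactly when each consecutive pair is part of a basis of $\Z^3$.

By the sieve, the labels of any labelled $d$-gon can thus be approximated by a common positive multiple of the labels of a good cone.
So we may choose the polygons $\Pi_k$ to be of this form while keeping (a)--(c).
Scaling all labels by one constant does not affect \eqref{nec}.
By Proposition~\ref{squares}, for large $k$ the good cone has no Reeb vector admitting a potential of constant scalar curvature.

Finally, replace $\Z^3$ by the sublattice generated by the labels.
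The cone remains good.
By \cite{Ler2}, the associated manifold is simply connected and has second Betti number $d-3$.
\end{proof}

\section{Appendix}\label{appendix}
This section proves Proposition~\ref{existence}.
The estimates follow Chen and Cheng \cite{CC1,CC2}, with some simplifications due to the torus action.
By Example~\ref{interval} we may assume $m\geq2$.

\subsection{Complex coordinates}
Identify the affine hull of $P$ with $\R^m$ and fix $u_0\in\cU(P)$.
It defines a Sasaki structure on $N$ with contact form $\eta_0$ and transversal K\"ahler form $\omega_0$.
All functions on $N$ below are torus-invariant, hence basic.

We recall the standard dictionary \cite{Ab,FOW,Le}.
The free orbits are parametrised by $\rho\in\R^m$, where $\rho_j=\log|z_j|^2$ in transversal holomorphic coordinates.
With a suitable normalisation, $\omega_0=i\partial\bar\partial\Phi_0(\rho)$, where $\Phi_0$ is the Legendre transform of $u_0$.
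If $\Phi$ is the Legendre transform of $u\in\cU(P)$, then $\varphi=\Phi-\Phi_0$ extends smoothly to $N$, and $\omega=\omega_0+i\partial\bar\partial\varphi>0$.
Every such $\varphi$ arises in this way.
The momentum map is $x=\nabla\Phi(\rho)$, and $\tr_\omega\Ric(\omega)=S(u)(x)$.

Let $d\mu$ be the constant multiple of $\eta_0\wedge\omega^m$ which pushes forward to $\det\nabla^2\Phi\,d\rho=dx$.
Define $d\mu_0$ in the same way, and write $d\mu=e^Fd\mu_0$.
Set
\[
\Delta=\tr_\omega i\partial\bar\partial,\qquad \Delta_0=\tr_{\omega_0}i\partial\bar\partial,\qquad \tau=\tr_{\omega_0}\omega,\qquad \tau'=\tr_\omega\omega_0 .
\]
On basic functions, $\Delta$ and $\Delta_0$ may be integrated by parts against $d\mu$ and $d\mu_0$, respectively.
Norms $|\cdot|$ of forms refer to $\omega$ and norms $|\cdot|_0$ to $\omega_0$, so that $|\partial w|_0^2\leq\tau|\partial w|^2$.

The boundary behaviour of $u_0$ gives constants $c,C>0$ with
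\begin{equation}\label{decay}
c|\rho|-C\leq-\log\det\nabla^2\Phi_0\leq C(1+|\rho|).
\end{equation}
Let $h_P$ be the support function of $P$.
Since $\Phi\leq\Phi(0)+h_P$ and $\Phi_0\geq h_P-C$, we have $\sup\varphi\leq\varphi(0)+C$.
Also $\nabla\varphi$ is bounded as a function of $\rho$.
Hence every $\varphi$ as above satisfies
\begin{equation}\label{growth}
\varphi\geq\sup\varphi-C(1+|\rho|),\qquad\osc\varphi=\osc(u-u_0),
\end{equation}
the equality being a general property of the Legendre transform.

\subsection{A priori estimates}

\begin{lemma}\label{apriori}
Let $u\in\cU(P)$ be normalised at $x_0$ and solve $S(u)=A$.
Suppose that $\cL_A(f)\geq\lambda\int_{\partial P}f\,d\sigma$ for all continuous convex $f$ normalised at $x_0$.
Shift $\varphi$ so that $\sup\varphi=0$.
Then $\omega\geq C^{-1}\omega_0$ and $\varphi$ is bounded in every $C^k$ norm, with bounds depending only on $\lambda$, on the $C^l$ norms of $A$, and on the background data.
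\end{lemma}
\begin{proof}
The equation reads $\Delta F=h$, where $h:=\tr_\omega\Ric(\omega_0)-A(x)$.
Since $\Delta\varphi=m-\tau'$, we can fix $\Lambda>0$ with
\begin{equation}\label{Lam}
\Delta(F+\Lambda\varphi)\leq C-\tau',\qquad\Delta(F-\Lambda\varphi)\geq2\tau'-C .
\end{equation}

\smallskip\noindent\emph{Step 1: the entropy.}
By \eqref{parts}, $\cL_A(u)=m|P|$, so $\int_{\partial P}u\,d\sigma\leq C$.
Integrating the non-negative convex function $u$ along lines gives $\int_P|\nabla u|\,dx\leq C$.
Concavity of $\log\det$ and \eqref{parts} give
\[
\int_P\big(\log\det\nabla^2u_0-\log\det\nabla^2u\big)\,dx\leq\cL_A(u_0)-m|P|\leq C .
\]
Now $F=-\log\det\nabla^2u(x)-\log\det\nabla^2\Phi_0(\rho)$ with $\rho=\nabla u(x)$.
Hence \eqref{decay} yields $\int F\,d\mu\leq C$.
Since $|F|e^F\leq Fe^F+1$, the $\mu$-average $b$ of $\sqrt{1+F^2}$ is bounded.

\smallskip\noindent\emph{Step 2: bounds for $\varphi$ and $F$.}
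The transversal Calabi--Yau theorem \cite{EK} gives $\psi$ with $\sup\psi=0$ and
\[
(\omega_0+i\partial\bar\partial\psi)^m=b^{-1}\sqrt{1+F^2}\,\omega^m .
\]
It is torus-invariant by uniqueness.
For $0<\theta\leq1$ put $H=F+\theta\psi-\Lambda\varphi$.
By \eqref{Lam} and the arithmetic-geometric mean inequality,
\[
\Delta H\geq\tau'+c\,\theta\,(1+F^2)^{1/2m}-C .
\]
Take a transversal coordinate ball $\{|z|\leq1\}$ of fixed size, centred at a maximum point of $H$.
For small $\alpha>0$ let $v=e^{\alpha H}(1-c_1\alpha|z|^2)$.
If $c_1>0$ is small, then $\Delta\log(1-c_1\alpha|z|^2)\geq-\alpha\tau'$.
Therefore $\Delta v\geq v\,\Delta\log v\geq-Cv$ on the set $Z=\{|F|\leq C_\theta\}$, and $\Delta v\geq0$ outside it, for a suitable constant $C_\theta$.

On $Z$, the determinant of $\omega$ is bounded above and below, and $H\leq C_\theta-\Lambda\varphi$.
The Alexandrov--Bakelman--Pucci estimate gives
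\[
c_1\alpha\,e^{\alpha\sup H}\leq C_\theta\Big(\int e^{-2m\alpha\Lambda\varphi}\,d\mu_0\Big)^{1/2m}.
\]
By \eqref{decay} and \eqref{growth}, the integral is bounded once $\alpha$ is fixed small enough.
Thus $H\leq C_\theta$, and \eqref{growth} applied to $\psi$ gives $F\leq C_\theta-\theta\psi\leq C_\theta+C\theta|\rho|$.

Fix $\theta$ so small that $\sqrt{1+F^2}\,d\mu$ has density at most $Ce^{-c|\rho|/2}$ with respect to $d\rho$.
Then $\int_P|\nabla u|^{2m}dx\leq C$, and the same holds for the Legendre transform of $\Phi_0+\psi$.
Morrey's inequality and \eqref{growth} bound $\varphi$ and $\psi$, and so $F\leq C$.
At a minimum point of $F+\Lambda\varphi$, \eqref{Lam} gives $me^{-F/m}\leq\tau'\leq C$.
Hence $|F|\leq C$ everywhere.
In particular,
\begin{equation}\label{traces}
\tau,\tau'\geq c,\qquad\tau\leq C(\tau')^{m-1},\qquad\tau'\leq C\tau^{m-1},\qquad|h|\leq C\tau' .
\end{equation}

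\smallskip\noindent\emph{Step 3: $L^p$ bounds for the traces.}
The Aubin--Yau inequality reads
\begin{equation}\label{AY}
\Delta\log\tau\geq\tau^{-1}\Delta_0F-C\tau' .
\end{equation}
Given $p\geq1$, take $\kappa\geq p+1$ large and put $v=e^{-\kappa(F+\Lambda\varphi)}\tau$.
By \eqref{Lam} and \eqref{AY}, $\Delta\log v\geq\tau^{-1}\Delta_0F+\tau'-C_p$.
Multiply by $v^p$ and integrate.
With $Y=F-\kappa(F+\Lambda\varphi)$, we get
\[
p\int v^p|\partial\log v|^2d\mu+\int v^p(\tau'-C_p)\,d\mu\leq-\int v^{p-1}e^Y\Delta_0F\,d\mu_0 .
\]
Here $-\Delta_0F=(\Delta_0Y+\kappa\Lambda\Delta_0\varphi)/(\kappa-1)\leq\Delta_0Y/(\kappa-1)+2\Lambda\tau$.
Integration by parts and completion of the square give
\[
\int v^{p-1}e^Y\Delta_0Y\,d\mu_0\leq\frac{(p-1)^2}4\int v^{p-1}e^Y|\partial\log v|_0^2\,d\mu_0\leq\frac{p^2}4\int v^p|\partial\log v|^2d\mu .
\]
As $\kappa-1\geq p$, this term is absorbed, and $\int v^p\tau'\,d\mu\leq C_p\int v^p\,d\mu$.
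By \eqref{traces}, $\int\tau^{p+1/(m-1)}d\mu_0\leq C_p\int\tau^pd\mu_0$.
H\"older's inequality now bounds $\tau$, and hence $\tau'$, in every $L^p$.

\smallskip\noindent\emph{Step 4: Moser iteration.}
Suppose that a smooth function $w>0$ satisfies
\begin{equation}\label{moser}
\int|\partial w^{q/2}|^2d\mu\leq Cq^2\int(\tau')^2w^q\,d\mu\qquad\text{for all }q\geq2 .
\end{equation}
Choose $r<2$ whose Sobolev exponent $r^*$ on $N$ exceeds $2$, and choose $r'\in(2,r^*)$.
The Sobolev inequality, H\"older's inequality and Step~3 give $\|w^{q/2}\|_{r^*}\leq Cq\|w^{q/2}\|_{r'}$.
Iteration yields $\sup w\leq C\|w\|_{r'}$, and interpolation yields $\sup w\leq C\|w\|_1$.

We first take $w=1+e^{F/2}|\partial F|^2$.
In an $\omega$-unitary frame, Bochner's formula and the identity $\Ric(\omega)=\Ric(\omega_0)-i\partial\bar\partial F$ give
\begin{align*}
e^{-F/2}\Delta w={}&\sum_{i,j}\big|F_{ij}+\tfrac12F_iF_j\big|^2+\sum_{i,j}|F_{i\bar j}|^2+2\operatorname{Re}\langle\partial h,\partial F\rangle\\
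&+\sum_{i,j}\Ric(\omega_0)_{i\bar j}F_{\bar i}F_j+\tfrac12h|\partial F|^2 .
\end{align*}
Thus $\Delta w\geq2e^{F/2}\operatorname{Re}\langle\partial h,\partial F\rangle-C\tau'w$.
Multiply by $w^{q-1}$, integrate, and move the derivative off $h$, using $\Delta F=h$ and $|h|\leq C\tau'$.
This gives
\[
(q-1)\int w^{q-2}|\partial w|^2d\mu\leq C\int(\tau')^2w^q\,d\mu+C(q-1)\int\tau'w^{q-1}|\partial w|\,d\mu ,
\]
which implies \eqref{moser}.
Since $\int|\partial F|^2d\mu=-\int Fh\,d\mu\leq C$, we conclude that $|\partial F|\leq C$.

Next we take $w=\tau$.
Multiply \eqref{AY} by $\tau^q$, integrate by parts, and use $|\partial F|_0^2\leq C\tau$.
We obtain
\[
q\int\tau^q|\partial\log\tau|^2d\mu\leq C\int\tau'\tau^q\,d\mu+Cq\int\tau^q|\partial\log\tau|\,d\mu ,
\]
which again implies \eqref{moser}.
Hence $\tau\leq C$.

\smallskip\noindent\emph{Step 5: higher derivatives.}
The forms $\omega$ and $\omega_0$ are now uniformly equivalent, and $F$ is uniformly Lipschitz.
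The local estimate of \cite{Wa}, applied in transversal charts, bounds $\varphi$ in $C^{2,\alpha}$ for some $\alpha>0$.
The momentum map $x$ involves only first derivatives of $\varphi$.
Schauder estimates, applied alternately to $\Delta F=h$ and to the differentiated equation $\omega^m=e^F\omega_0^m$, bound all further derivatives.
\end{proof}

\subsection{The continuity method}

\begin{proof}[Proof of Proposition~\ref{existence}]
Put $A_t=(1-t)S(u_0)+tA_P$.
Let $I$ be the set of $t\in[0,1]$ for which $S(u)=A_t$ has a solution in $\cU(P)$.
Then $0\in I$.
Each $\cL_{A_t}$ vanishes on affine functions.

To see that $I$ is open, consider
\[
(\varphi,l,t)\longmapsto\tr_\omega\Ric(\omega)-(A_t+l)(x),
\]
where $\varphi$ is invariant and of class $C^{4,\alpha}$, and $l$ is affine.
At a solution with $l=0$, the derivative in $\varphi$ is minus the Lichnerowicz operator.
This operator is self-adjoint and transversally elliptic \cite{BGS,EK}, and its kernel on invariant functions consists of the affine functions of $x$.
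So the derivative in $(\varphi,l)$ is surjective.
The implicit function theorem and elliptic regularity give smooth solutions of $S(u)=A_t+l$ for nearby $t$.
By \eqref{parts}, $\cL_{A_t+l}$ also vanishes on affine functions, which forces $l=0$.

In particular, $I$ contains $[0,t_0]$ for some $t_0>0$.
For $t\geq t_0$ and $f$ normalised,
\[
\cL_{A_t}(f)=(1-t)\cL_{S(u_0)}(f)+t\cL_P(f)\geq t_0\lambda\int_{\partial P}f\,d\sigma .
\]
Any solution can be normalised by subtracting an affine function.
So Lemma~\ref{apriori} shows that $I\cap[t_0,1]$ is closed.
Therefore $1\in I$.
\end{proof}

\end{document}
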